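# Unit Vector Flows and Discrete Minimal Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite bridgeless graph carries a flow whose values are unit vectors in $\mathbb R^3$, as conjectured by K. Jain. The vectors at each vertex can be chosen to lie in a plane, and the flow can be twisted by arbitrary rotations along the edges. Lengths other than one can also be prescribed, provided that no cut has a unique longest edge. We regard a unit vector flow as a discrete minimal surface and obtain its Gauss map as a limit of harmonic maps of high Morse index.

## 1. Introduction

A flow on a graph assigns a vector to each oriented edge, so that reversing an edge changes the sign and the vectors leaving any vertex add up to zero. Every flow vanishes on a bridge. K. Jain conjectured that this is the only obstruction to a flow whose values are unit vectors in $\mathbb R^3$ (see [3]). The statement is known as the $S^2$-flow conjecture.

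Thomassen [13] showed that a 3-valent graph has a unit vector flow in $\mathbb R^2$ only if it is bipartite, so the dimension three cannot be lowered. Relations with integer flows were studied by Wang, Cheng, Luo and Zhang [15], and relations with cycle covers by Mattiolo, Mazzuoccolo, Rajník and Tabarelli [7]. If $d$ even subgraphs cover all edges equally often, they give a unit vector flow in $\mathbb R^d$. A theorem of Bermond, Jackson and Jaeger [1] therefore gives one in $\mathbb R^7$ on every bridgeless graph. For $d=3$ such a cover requires a nowhere-zero 4-flow, which the Petersen graph lacks. Houdrouge, Miraftab and Morin [5] described $S^2$-flows on 3-valent graphs by drawings on the sphere and constructed further families. To our knowledge the general case has remained open.

The conjecture has a natural interpretation in the discrete surface theory of Kotani, Naito and Omori [6]. They study a 3-valent graph in $\mathbb R^3$ through the unit normal vectors at its vertices, without using faces. Following the Douglas–Radó comparison of area with Dirichlet energy, they show that a harmonic realization is minimal when it is conformal, that is, when the three edges at each vertex have equal length. These two conditions say precisely that the edge vectors form a flow of constant length. Jain's conjecture is thus an existence problem for discrete minimal surfaces, although flows are not considered in [6].

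We take the normal vector field as the unknown and look for critical points of its Dirichlet energy on a subdivision of the graph. Harmonicity gives the flow condition. Conformality comes from comparing length with energy: a critical point of large Morse index must be long, and a long map of nearly the least possible energy has edges of nearly equal length. The absence of bridges is exactly what provides a homology class of large degree at this energy.

Section 2 recalls the topology that we need, and Section 3 sets up the variational problem. In Section 4 we prove the conjecture (Theorem 4.1). The theorem is stronger in two respects: the vectors at each vertex are coplanar, whatever its degree, and arbitrary rotations may be inserted along the edges. We then prescribe unequal lengths (Theorem 4.5). Section 5 contains applications.

The cycles used below are those of Bott and Samelson [2], and the linear relation between length and homological degree in loop spaces is classical (see [4, 8]). We were led to expect a topological proof by the non-displaceability of the Lagrangian of equilateral triangles in $(S^2)^3$ studied by Smith [10], but no Floer theory is used here. Jain proposed his conjecture as one half of an approach to Tutte's 5-flow conjecture. Counterexamples to the other half have been announced by Ulyanov [14], and we claim nothing about 5-flows.

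## 2. The classical Morse theory and the Hopf fibration

We collect some standard facts; see [8] and [11] for details. Homology and cohomology have real coefficients.

**Fact 2.1.** *Let $F$ be a smooth function on a closed manifold. Suppose that, at each critical point in $\{F\le c\}$, the Hessian is positive definite on a subspace of codimension at most $d$. Then every compact subset of $\{F<c\}$ lies in a subset of $\{F<c\}$ having the homotopy type of a CW complex of dimension at most $d$.*

*Proof.* Take Morse functions $F_j$ converging to $F$ in $C^2$ [8, Corollary 6.8]. For large $j$, a regular sublevel set of $F_j$ contains the given compact set and lies in $\{F<c\}$. If it contained a critical point of index greater than $d$ for infinitely many $j$, a limit of these points would violate the hypothesis. Now apply [8, Theorem 3.5]. ∎

A finite graph $X=(V,E)$ may have loops and multiple edges. Here $E$ is the set of oriented edges. An edge $e$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e$, and $E_x$ is the set of edges with origin $x$. We fix a set $E^+$ containing one orientation of each edge, and put
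$$v=|V|,\qquad m=|E^+|\ge1 .$$
We also regard $X$ as a 1-complex whose edges are copies of $[0,1]$. Real flows on $X$ are then the real 1-cycles.

**Fact 2.2.** *A bridgeless graph has a nowhere-zero real flow.*

Indeed, each edge lies on a circuit, and a generic linear combination of the circuits vanishes nowhere.

Let $S^3$ be the unit quaternions and $S^2$ the imaginary ones. The Hopf map $h(q)=q\mathbf i\bar q$ is a principal circle bundle $S^3\to S^2$ with $|dh|\le2$. Write $C(X,\cdot)$ for the space of continuous maps.

**Fact 2.3.** *Composition with $h$ is a fibration $C(X,S^3)\to C(X,S^2)$. Its pull-back to a space with the homotopy type of a CW complex of dimension at most $d$ has no homology in degrees above $d+v$.*

*Proof.* The homotopy lifting property follows from that of $h$. Circle bundles over $X$ are trivial, so each fiber is homeomorphic to $C(X,S^1)$. The components of this space are homotopy equivalent to tori of dimension at most $v$. The assertion follows from the Serre spectral sequence with local coefficients. ∎

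Let $\sigma\in H^3(S^3)$ be the fundamental class, and let $\mathrm{ev}\colon C(X,S^3)\times X\to S^3$ be the evaluation map. A real flow $y$ defines a class $\omega_y\in H^2(C(X,S^3))$ by
$$\langle\omega_y,Z\rangle=\langle \mathrm{ev}^*\sigma,Z\times y\rangle \tag{2.1}$$
for 2-cycles $Z$. If $y$ is supported on a subgraph $Y$, then $\omega_y$ is pulled back from $C(Y,S^3)$.

## 3. Harmonic Gauss maps of subdivided graphs

### 3.1. Definition of flows and energy

**Definition 3.1.** A *connection* on $X$ is a map $R\colon E\to SO(3)$ with $R_{\bar e}=R_e^{-1}$. An *$R$-flow* is a map $a\colon E\to\mathbb R^3$ such that
$$a(e)=-R_e\,a(\bar e)\quad(e\in E),\qquad \sum_{e\in E_x}a(e)=0\quad(x\in V).$$
A *normal field* of $a$ is a map $n\colon V\to S^2$ with $\langle a(e),n(o(e))\rangle=0$ for all $e\in E$.

For the trivial connection, an $R$-flow is an ordinary flow. If $X$ is 3-valent and $|a|\equiv1$, the three vectors at a vertex meet at $120^\circ$, and $n$ is, up to sign, the normal vector field of [6].

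Fix a connection $R$ and an integer $k\ge4$. Divide each edge $e$ into $k$ equal parts by points $x_{e,0}=o(e),\dots,x_{e,k}=t(e)$, so that $x_{\bar e,i}=x_{e,k-i}$. Choose rotations $\rho_e$ of angle at most $\pi/k$ with $\rho_e^k=R_e$ and $\rho_{\bar e}=\rho_e^{-1}$.

Let $M$ be the closed manifold of all maps $u$ from the vertex set of the subdivided graph to $S^2$. For $u\in M$ put
$$u_{e,i}=\rho_e^{\,i}\,u(x_{e,i}),\qquad s_e(u)=\Bigl(k\sum_{i=0}^{k-1}|u_{e,i+1}-u_{e,i}|^2\Bigr)^{1/2}.$$
We have $u_{\bar e,i}=R_e^{-1}u_{e,k-i}$, and hence $s_{\bar e}=s_e$. The function $s_e^2$ is smooth, and we call it the *Dirichlet energy* of $e$. Unless another range is shown, sums over edges run over $E^+$.

We work in the open set
$$M^\circ=\{u\in M: s_e(u)^2<k\text{ for all }e\}.$$
There $|u_{e,i+1}-u_{e,i}|<1$, so the values of $u$ at adjacent vertices are at distance less than $1+\pi/k<2$. Joining them by shortest arcs gives a map $\hat u\in C(X,S^2)$ that depends continuously on $u$. Let
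$$P=\{(u,q)\in M^\circ\times C(X,S^3): h\circ q=\hat u\},\qquad p(u,q)=u .$$
Thus $p\colon P\to M^\circ$ is a pull-back of the fibration of Fact 2.3. We denote the pull-back of $\omega_y$ to $P$ by the same symbol.

### 3.2. Variational approach

The first variation produces flows.

**Lemma 3.2.** *Let $\mu_e=\mu_{\bar e}>0$, and let $u\in M^\circ$ be a critical point of $\sum\mu_es_e^2$. Then $u_{e,0},\dots,u_{e,k}$ advance along a great circle by a constant angle $\theta_e\in[0,\pi/3)$. Put*
$$b(e)=k\,u_{e,0}\times u_{e,1}.$$
*Then $e\mapsto\mu_eb(e)$ is an $R$-flow with normal field $u|_V$, and*
$$|b(e)|\le s_e\le k\theta_e\le|b(e)|+1. \tag{3.1}$$

*Proof.* Varying $u(x_{e,i})$ for $0<i<k$ gives $u_{e,i}\times(u_{e,i-1}+u_{e,i+1})=0$. Hence $k\,u_{e,i}\times u_{e,i+1}=b(e)$ for all $i$. All angles between consecutive points are less than $\pi/3$, so the first assertion follows. Also,
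$$b(\bar e)=R_e^{-1}(k\,u_{e,k}\times u_{e,k-1})=-R_e^{-1}b(e).$$
Varying $u(x)$ for $x\in V$ gives $u(x)\times\sum_{e\in E_x}\mu_eu_{e,1}=0$, that is, $\sum_{e\in E_x}\mu_eb(e)=0$. Clearly $b(e)$ is orthogonal to $u(o(e))$.

Finally, $|b(e)|=k\sin\theta_e$ and $s_e=2k\sin(\theta_e/2)$. In particular $\theta_e\le\pi s_e/(2k)<\pi/(2\sqrt k)$, and so $k(\theta_e-\sin\theta_e)\le k\theta_e^3/6<1$. This proves (3.1). ∎

We call $F\colon M\to\mathbb R$ an *energy* if $F=\Psi\bigl((s_e^2)_{e\in E^+}\bigr)$, where $\Psi$ is smooth and has positive partial derivatives. A critical point of $F$ is a critical point of $\sum\mu_es_e^2$, where $\mu_e$ is the value of $\partial_e\Psi$ at that point. The second variation bounds its index by its length.

**Lemma 3.3.** *At a critical point $u\in M^\circ$ of an energy, the Hessian is positive definite on a subspace of codimension at most $2v+\sum k\theta_e/\pi$.*

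*Proof.* Consider the variations that fix $u|_V$. They form a subspace of codimension $2v$, on which each $d(s_e^2)$ vanishes. On this subspace the Hessian is therefore the direct sum of positive multiples of the Hessians of the $s_e^2$.

Fix $e$ and write $\theta=\theta_e$. Take the great circle of Lemma 3.2 as the equator. Give the $i$-th point longitude $i\theta+\alpha_i$ and latitude $\beta_i$, where $\alpha_0=\alpha_k=\beta_0=\beta_k=0$. The squared distance between consecutive points is
$$2-2\cos\beta_i\cos\beta_{i+1}\cos(\theta+\alpha_{i+1}-\alpha_i)-2\sin\beta_i\sin\beta_{i+1}.$$
The quadratic part of $s_e^2/k$ is thus
$$\cos\theta\sum_i(\alpha_{i+1}-\alpha_i)^2+\Bigl(2\cos\theta\sum_i\beta_i^2-2\sum_i\beta_i\beta_{i+1}\Bigr).$$
The first form is positive definite. The second has the eigenvalues $2\cos\theta-2\cos(\pi j/k)$ for $1\le j<k$, of which at most $k\theta/\pi$ are non-positive. ∎

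From now on we put $\kappa=3v+m$.

**Proposition 3.4.** *Let $F$ be an energy with $\{F\le c\}\subset M^\circ$. Suppose that $\sum s_e\le L$ at every critical point in $\{F\le c\}$. Then*
$$H_i\bigl(p^{-1}\{F<c\}\bigr)=0\qquad\text{for } i>L/\pi+\kappa .$$

*Proof.* By Lemma 3.3 and (3.1), Fact 2.1 applies with $d=2v+(L+m)/\pi$. Every cycle lies over a compact subset of $\{F<c\}$. By Facts 2.1 and 2.3, it bounds in $p^{-1}\{F<c\}$ if its degree exceeds $d+v$. Since $d+v\le L/\pi+\kappa$, we are done. ∎

### 3.3. A family of long maps

Let $N$ be a positive even integer, and put
$$\Lambda=(2N+1)\pi,\qquad T=(S^2)^{Nm}.$$
In what follows, the subdivision is always chosen with $k>4m\Lambda^2$. We write a point of $T$ as $z=(z_{e,j})$, where $e\in E^+$ and $1\le j\le N$. Let $\tau_{e,j}\in H^2(T)$ be the fundamental class of the corresponding factor. These classes commute, their squares vanish, and their product generates $H^{2Nm}(T)$.

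**Proposition 3.5.** *There is a continuous map $\Theta\colon T\to P$ such that $s_e\le\Lambda$ on $p(\Theta(T))$ for every $e$, and*
$$\Theta^*\omega_y=\sum_{e,j}\pm\, y(e)\,\tau_{e,j} \tag{3.2}$$
*for every real flow $y$.*

*Proof.* For $z\in T$, define $q_z\colon X\to S^3$ on the edge $e\in E^+$ by
$$q_z(t)=(-1)^{j-1}\exp\bigl(\pi(Nt-j+1)z_{e,j}\bigr),\qquad \frac{j-1}N\le t\le\frac jN,$$
and let $q_z=1$ on $V$. Each edge runs through $N$ half great circles between $1$ and $-1$. Since $N$ is even, $q_z$ is continuous.

Let $z_{e,j}$ vary over $S^2$ with the other coordinates fixed. Then $q_z$ changes only on the $j$-th interval of $e$. The product of $S^2$ with the interior of this interval is mapped diffeomorphically onto $S^3\setminus\{\pm1\}$. By (2.1), $\omega_y$ takes the value $\pm y(e)$ on this sphere. So the pull-back of $\omega_y$ by $z\mapsto q_z$ is the right-hand side of (3.2).

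The map $h\circ q_z$ has speed at most $2\pi N$. Let $u_z\in M$ be its restriction to the vertices of the subdivision. Then
$$|(u_z)_{e,i+1}-(u_z)_{e,i}|\le\frac{2\pi N}k+\frac\pi k=\frac\Lambda k .$$
Hence $s_e(u_z)\le\Lambda$, and $u_z\in M^\circ$.

The maps $\hat u_z$ and $h\circ q_z$ are everywhere within spherical distance $4\pi N/k<\pi$ of each other. They are therefore homotopic through shortest arcs, continuously in $z$. Lifting this homotopy deforms the family $q_z$ into a family $q_z'$ with $h\circ q_z'=\hat u_z$. Put $\Theta(z)=(u_z,q_z')$. ∎

## 4. Convergence of the harmonic flows

### 4.1. Unit vector flows

**Theorem 4.1.** *Let $X$ be a finite bridgeless graph, and let $R$ be any connection on $X$. Then there is an $R$-flow $a$ which has a normal field and satisfies $|a(e)|=1$ for every edge $e$. In particular, the $S^2$-flow conjecture holds.*

*Proof.* Take a nowhere-zero real flow $y$. By (3.2),
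$$\langle\Theta^*\omega_y^{Nm},[T]\rangle=\pm(Nm)!\prod_{e\in E^+} y(e)^N\ne0 .$$
Let $F=\sum s_e^2$ and $c=m\Lambda^2+1$. Since $c<k$, we have $\{F\le c\}\subset M^\circ$. The cycle $\Theta(T)$ lies over $\{F<c\}$, and so
$$H_{2Nm}\bigl(p^{-1}\{F<c\}\bigr)\neq0 .$$
Apply Proposition 3.4 with $L=\pi(2Nm-\kappa-1)$. It shows that $F$ has a critical point $u$ with
$$\sum s_e^2\le m\Lambda^2+1,\qquad \sum s_e>L=m\Lambda-\pi(m+\kappa+1).$$
These two inequalities force $u$ to be nearly conformal:
$$\sum(s_e-\Lambda)^2=\sum s_e^2-2\Lambda\sum s_e+m\Lambda^2\le1+2\pi(m+\kappa+1)\Lambda .$$
By Lemma 3.2, $a_N=b/\Lambda$ is an $R$-flow with normal field $n_N=u|_V$, and
$$|a_N(e)|=1+O(N^{-1/2}),$$
with a constant depending only on $X$.

Now let $N\to\infty$. The pairs $(a_N,n_N)$ form a bounded sequence in the fixed space $(\mathbb R^3)^E\times(S^2)^V$, and the conditions of Definition 3.1 are closed. Any accumulation point has the required properties. ∎

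**Remark 4.2.** The hypothesis on $X$ was used only to make $\prod y(e)$ nonzero. If $X$ has a bridge, the conclusion fails for the trivial connection.

### 4.2. Flows of prescribed lengths

Let $w\colon E\to(0,\infty)$ satisfy $w_{\bar e}=w_e$. We call $w$ *admissible* if, in every nonempty edge cut, the maximum of $w$ is attained on at least two edges.

Let $\lambda_1>\dots>\lambda_r$ be the values of $w$, and put $\lambda_{r+1}=0$. Let $X_j$ be the subgraph with vertex set $V$ formed by the edges with $w_e\ge\lambda_j$. Then $w$ is admissible if and only if every $X_j$ is bridgeless. We assume this from now on, and write $m_j$ for the number of unoriented edges of $X_j$, with $m_0=0$.

The constructions of Sections 3.1 and 3.2 apply to each $X_j$, with the same $k$, $\rho_e$ and $\kappa$. They give fibrations $p\colon P_j\to M_j^\circ$, compatible with restriction to smaller subgraphs. Choose a nowhere-zero real flow $y_j$ on $X_j$, and put
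$$\Omega_j=\prod_{i=1}^j\omega_{y_i}^{\,N(m_i-m_{i-1})}\in H^{2Nm_j}(P_j).$$
By (3.2) and induction on $j$, the pull-back of $\Omega_j$ to $T$ is a nonzero multiple of the product of all $\tau_{e,l}$ with $e$ in $X_j$. In particular,
$$\Theta^*\Omega_r\ne0. \tag{4.1}$$

We shall show that $\Omega_r$ vanishes over the maps of small weighted length. Call a subset of $M_j^\circ$ *monotone* if it has the form $\{u:(s_e(u)^2)_e\in D\}$, where $D$ is a relatively open subset of $[0,k)^{m_j}$ that is stable under decreasing the coordinates. Finite unions and intersections of monotone sets are monotone.

**Lemma 4.3.** *Let $W\subset M^\circ_j$ be monotone, and suppose that $\sum_{e\in X_j}s_e\le L$ on $W$. Then $H^i(p^{-1}W)=0$ for $i>L/\pi+\kappa$.*

*Proof.* It suffices to prove this for homology. A cycle lies over a compact subset of $W$, whose image under $(s_e^2)_e$ is a compact set $K\subset D$. Choose $\varepsilon>0$ with $K+3\varepsilon(1,\dots,1)\subset D$, and put
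$$\Psi_0(t)=\min_{t'\in K}\max_e\,(t_e-t_e').$$
This function is continuous, non-decreasing in each variable, and non-positive on $K$. If $t$ has non-negative coordinates and $\Psi_0(t)\le3\varepsilon$, then $t\in D$.

Mollify $\Psi_0$ and add a small positive multiple of $\sum t_e$. This gives an energy $F$ that differs from $\Psi_0((s_e^2)_e)$ by less than $\varepsilon$ everywhere. The cycle lies over $\{F<2\varepsilon\}$, and $\{F\le2\varepsilon\}\subset W$. By Proposition 3.4, the cycle bounds if its degree exceeds $L/\pi+\kappa$. ∎

Put
$$\mathcal L=\sum w_e(s_e-\Lambda),\qquad C=\pi\lambda_1(\kappa+m+3).$$
The constant $C$ does not depend on $N$.

**Lemma 4.4.** *The class $\Omega_r$ vanishes on $p^{-1}\{u\in M^\circ:\mathcal L(u)\le-C\}$.*

*Proof.* For $i\le j$, let $U_i\subset M_j^\circ$ be the monotone set defined by
$$\sum_{e\in X_i}s_e<\pi(2Nm_i-\kappa-2).$$
We show by induction on $j$ that $\Omega_j$ vanishes over $U_1\cup\dots\cup U_j$.

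Put $W=U_1\cup\dots\cup U_{j-1}$, which is empty for $j=1$. The class $\Omega_j$ is a multiple of the pull-back of $\Omega_{j-1}$, so it vanishes over $W$ by the induction hypothesis. Lemma 4.3 gives
$$H^{2Nm_j}(p^{-1}U_j)=0,\qquad H^{2Nm_j-1}\bigl(p^{-1}(U_j\cap W)\bigr)=0 .$$
By the Mayer–Vietoris sequence, $\Omega_j$ vanishes over $U_j\cup W$. This completes the induction.

If $u\in M^\circ$ lies in none of $U_1,\dots,U_r$, then
$$\mathcal L(u)=\sum_{j=1}^r(\lambda_j-\lambda_{j+1})\sum_{e\in X_j}(s_e-\Lambda)\ge-\pi\lambda_1(\kappa+2+m)>-C .$$
Hence $\{\mathcal L\le-C\}\cap M^\circ$ is contained in $U_1\cup\dots\cup U_r$. ∎

The deformation in the next proof is in the spirit of Struwe's monotonicity argument [12].

**Theorem 4.5.** *Let $X$ be a finite graph, $R$ a connection, and $w$ an admissible length function. Then there is an $R$-flow $a$ which has a normal field and satisfies $|a(e)|=w_e$ for every edge $e$.*

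*Proof.* Write the normalized weighted energy as length plus a conformality defect:
$$F=\sum\frac{w_e(s_e^2-\Lambda^2)}{2\Lambda}=\mathcal L+G,\qquad G=\sum\frac{w_e(s_e-\Lambda)^2}{2\Lambda}\ge0 .$$
By Proposition 3.5, $F\le0$ on $p(\Theta(T))$. On the compact set $Z=\{G\le2C\}\subset M$ we have
$$|s_e-\Lambda|\le\sqrt{4C\Lambda/\lambda_r}. \tag{4.2}$$
For large $N$, therefore, $0<s_e<2\Lambda$ on $Z$. So $Z\subset M^\circ$, and $G$ is smooth near $Z$.

Fix a smooth function $\chi\colon\mathbb R\to[0,\infty)$, independent of $N$, such that $\chi(x)\ge C-x$ for all $x$ and $\chi(x)=0$ for $x\ge2C$. For $0\le t\le1$, put
$$F_t=F+t\chi(G).$$
These are smooth functions on $M$. We claim that some $F_t$ has a critical point in $Z$.

Suppose not. Define $\xi_t=-\chi(G)\nabla F_t/|\nabla F_t|^2$ near $Z$, and $\xi_t=0$ elsewhere. This is a smooth time-dependent vector field supported in $Z$, so its flow preserves $M^\circ$. Along a trajectory,
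$$\frac d{dt}F_t(u(t))=\chi(G)+\langle\nabla F_t,\xi_t\rangle=0 .$$
At time $1$, the image of $p(\Theta(T))$ therefore lies in $\{F_1\le0\}$. There
$$\mathcal L=F_1-G-\chi(G)\le-C .$$
Lift this homotopy to $P$. Lemma 4.4 gives $\Theta^*\Omega_r=0$, which contradicts (4.1). The claim follows.

Let $u\in Z$ be a critical point of $F_t$. By (4.2),
$$\frac{\partial F_t}{\partial s_e}=\frac{w_es_e}\Lambda+t\chi'(G)\frac{w_e(s_e-\Lambda)}\Lambda=w_e+O(N^{-1/2}).$$
For large $N$, the numbers $\mu_e=s_e^{-1}\,\partial F_t/\partial s_e$, evaluated at $u$, are positive, and $u$ is a critical point of $\sum\mu_es_e^2$. By Lemma 3.2, $a_N(e)=\mu_eb(e)$ is an $R$-flow with a normal field, and
$$|a_N(e)|=\frac{|b(e)|}{s_e}\,\frac{\partial F_t}{\partial s_e}=w_e+O(N^{-1/2}).$$
We pass to an accumulation point, as in the proof of Theorem 4.1. ∎

**Remark 4.6.** Admissibility depends only on the order of the values of $w$, and it is the weakest sufficient condition of this kind. Indeed, suppose that some cut has a unique longest edge. After a strictly increasing change of the values, that edge is longer than all the other edges of the cut together. No ordinary flow has these new lengths.

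## 5. Several applications

### 5.1. Discrete minimal surfaces

**Corollary 5.1.** *Let $X$ be a connected finite bridgeless 3-valent graph with universal cover $\tilde X$, and let $\varrho\colon\pi_1(X)\to SO(3)$ be a homomorphism. There is a harmonic map $\Phi\colon\tilde X\to\mathbb R^3$, all of whose edges have length one, that is equivariant under rigid motions with rotational part $\varrho$. If $\varrho$ is trivial, $\Phi$ descends to the maximal abelian cover.*

*Proof.* Choose a lift $\tilde x$ of each vertex $x$. For $e\in E$, let $\tilde e$ be the lift starting at the chosen lift of $o(e)$. It ends at $\gamma_e$ times the chosen lift of $t(e)$, for a unique $\gamma_e\in\pi_1(X)$. Apply Theorem 4.1 with $R_e=\varrho(\gamma_e)$. Then $\gamma\tilde e\mapsto\varrho(\gamma)a(e)$ is an ordinary unit vector flow on the tree $\tilde X$. Integrating it gives $\Phi$. For trivial $\varrho$, the group acts on the image by translations, so its commutator subgroup acts trivially. ∎

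These are the local conditions under which the mean curvature vanishes in [6, §3.3], and the $K_4$ lattice discussed there is the basic example. We do not assert that $\Phi$ is injective or that its periods form a lattice.

### 5.2. Geodesic nets on spheres

By an *immersed stationary net* we mean a map from a graph that sends each edge to a non-constant geodesic segment, so that the outgoing unit tangent vectors at each vertex sum to zero. Edges may cross or overlap, and vertices may coincide.

**Corollary 5.2.** *Let $d\ge2$. A finite graph admits an immersed stationary net in the round sphere $S^d$ if and only if it is bridgeless.*

*Proof.* Given such a net, the angular momentum $\gamma\wedge\gamma'$ of its unit-speed edges is a nowhere-zero flow with values in $\bigwedge^2\mathbb R^{d+1}$. So the graph has no bridge.

Conversely, take $a$ and $n$ from Theorem 4.1 with the trivial connection. Both $n(o(e))$ and $n(t(e))$ lie on the great circle orthogonal to $a(e)$. Rotate the first about $a(e)$ through a positive angle until it reaches the second. The outgoing unit tangent vectors at $x$ are $a(e)\times n(x)$ for $e\in E_x$, and their sum is zero. This is a net in $S^2\subset S^d$. ∎

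For 3-valent graphs, the passage between flows and spherical drawings is that of [5]. Nabutovsky and Parsch [9, §2] ask which 3-valent graphs occur as stationary nets in the round $S^3$. Corollary 5.2 answers the immersed form of their question. The embedded form is not decided here.

### 5.3. Plane graphs

**Corollary 5.3.** *Every connected loopless plane graph can be mapped into $\mathbb R^3$ so that all edges have length one and the boundary of each face lies in a plane.*

*Proof.* The dual graph is bridgeless, so Theorem 4.1 gives it a unit vector flow with a normal field. Transfer the vectors to the edges of the original graph. They sum to zero around every face, so they are the differences of a function on the vertices. Around each face they are orthogonal to a common unit vector. ∎

This statement also follows from the four color theorem. The proof above does not use that theorem.
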